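# THE LIMITING POSTERIOR DISTRIBUTION OF DIRICHLET MIXTURES AT SMOOTH DENSITIES

Claude

*Autonomous unpublished manuscript*

We determine the asymptotic form of the posterior distribution in a Dirichlet mixture of normals, on the scale of the estimation error of the density. The bandwidth is of order $n^{-a}$ and the prior precision of order $n^b$, where $0\le b\le a<1$. The true density is smooth and positive near the interval of interest and arbitrary elsewhere. We show that the centered posterior is asymptotically Gaussian in $L_2$, with the covariance of a sinc kernel estimator. The posterior mean, however, differs from this estimator by a sinusoidal ripple of the same order as the standard error, whose amplitude we compute. For the usual Dirichlet process with fixed precision, credible balls therefore have coverage tending to zero, and pointwise credible intervals undercover by an explicit amount that grows with undersmoothing. If the precision is of the order of the inverse bandwidth, the ripple vanishes and the Bernstein–von Mises theorem holds. The proof compares the posterior on short windows with a periodic model, which is solved by means of the Schur parameters of the Dirichlet process.

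**1. Introduction.** Dirichlet mixtures of normals were proposed as a Bayesian counterpart of kernel estimators [6, 15], and have become the standard Bayesian method for density estimation (cf. [5]). Their frequentist theory is mostly a theory of rates. Ghosal and van der Vaart [9] obtained a nearly parametric rate when the true density is itself a normal mixture. In [10] they obtained the rate $n^{-2/5}$, up to a logarithmic factor, for twice differentiable densities and a bandwidth of order about $n^{-1/5}$. Later work treats arbitrary smoothness and adaptation [14, 20], other norms [19] and location-scale mixtures [1]. These results place the posterior in a ball whose radius is known up to a logarithmic factor. They do not say what the posterior looks like inside this ball, whether the Bayes estimator is in fact a kernel estimator, or whether the credible intervals drawn around it are confidence intervals.

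For Gaussian priors such questions can be answered by conjugacy. Cox [3] and Freedman [8] showed that credible balls can have zero coverage, but coverage is restored if the prior undersmooths [12, 24]. For nonconjugate priors, Bernstein–von Mises theorems are available for functionals and in weak norms [2, 18], and for finite-dimensional parameters of semiparametric mixtures [7]. These concern quantities that are estimable at the rate $n^{-1/2}$. We know of no limit theorem for the posterior distribution of the density itself under a Dirichlet mixture.

In this paper we prove such a theorem. For a bandwidth $\sigma$, let $\tilde p_n$ be the sinc kernel estimator (cf. [4]) with frequency cutoff $K=\sigma^{-1}\sqrt{\log(n\sigma)}$, and let $v_n$ be its standard error. We show that a draw from the posterior has the form

$$
p\approx\tilde p_n+v_n\sqrt2\,\tau\cos\varphi_n+v_n\,\mathbb S(K\,\cdot),\qquad \tau^2=\frac{a-b}{2(1-a)} .
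$$

Here $\mathbb S$ is a stationary Gaussian process with unit variance, and the last term is the posterior spread that a Bernstein–von Mises theorem would predict. The middle term is a ripple of frequency $K$. It is not a feature of the true density, and is present however smooth that density is. Its phase $\varphi_n$ is fixed by the data, so that it contributes to the error of the posterior mean but not to the width of credible sets. Thus undersmoothing does not restore coverage for Dirichlet mixtures.

The ripple has a heuristic explanation. Normal components placed on a lattice with spacing $2\pi/\omega$ reproduce a smooth density up to an oscillation of amplitude about $2e^{-\sigma^2\omega^2/2}$. This costs $ne^{-\sigma^2\omega^2}$ in log likelihood per unit length. On the other hand, one more component costs about $(a-b)\log n$ in log prior probability. Balancing the two gives $\omega\sim K$ and the amplitude in the display.

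To make this rigorous, we need the prior probability of a configuration up to a factor $1+o(1)$ per component, whereas the usual estimates lose a power of $n$ per component. We obtain this precision on the circle, where the Schur parameters of a Dirichlet process are independent. This fact is a limiting case of a theorem of Killip and Nenciu [11], and we do not claim it as new. A parallel link between beta ensembles and Dirichlet processes on the line appears in work of Nakano, Trinh and Trinh. The size of the ripple is then tied to the number of components by Jensen's formula, which Polyanskiy and Wu [17] used to count the atoms of a maximum likelihood estimator. We pass from the circle to the line by exchanging pieces of two random measures, a device from statistical mechanics. The phase is handled by a discrete form of Stein's identity [22].

1.1. *Notation.* The observations $X_1,X_2,\ldots$ are i.i.d. with density $p_0$ on $\mathbb R$ and law $P_0$, and $\mathbb P_n$ is their empirical measure. The $N(0,\sigma^2)$ density is $\phi_\sigma$, and $p_G=\phi_\sigma*G$ for a measure $G$. We identify a density with the measure it defines, and write $G|_J$ for the restriction of $G$ to $J$. The Dirichlet process with base measure $\alpha$ is $D_\alpha$. For an interval $\mathcal I$ fixed below, $\|\cdot\|_2$ is the norm of $L_2(\mathcal I)$, and $W_1,W_2$ are the Wasserstein distances.

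We put $\ell=\log n$ and $\varepsilon_n=(n\sigma)^{-1/2}$. The symbol "$\lesssim$" denotes inequality up to a constant, and "$\asymp$" inequality in both directions. The constants $C$ (large) and $\delta$ (small and positive) may change from line to line. A quantity is $O(n^{-\infty})$ if it is $O(n^{-C})$ for every $C$.

1.2. *Assumptions.* The prior is the law of $p_F$, where $F\sim D_\alpha$ and $\alpha=c\bar\alpha$ for a fixed probability measure $\bar\alpha$. The bandwidth and the precision are deterministic, with

$$
\sigma\asymp n^{-a},\qquad c\asymp n^b,\qquad 0<a<1,\quad 0\le b\le a .
$$

The usual Dirichlet process has $b=0$. We fix a compact interval $\mathcal I$ and assume that, on some neighborhood of $\mathcal I$:

- $p_0$ is positive and Hölder smooth of some order $\beta$ with $a\ge1/(2\beta+1)$;
- $\bar\alpha$ has a positive, Hölder continuous density.

Nothing is assumed about $p_0$ or $\bar\alpha$ elsewhere. The first condition makes the bias negligible. It holds for a twice continuously differentiable density and $\sigma=n^{-1/5}$.

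1.3. *Organization.* The limit theorem is stated in Section 2 and its consequences for credible sets in Section 3. Section 4 treats the Dirichlet process on the circle. Sections 5 and 6 contain approximation results and prior estimates, which give a preliminary uniform bound on the posterior in Section 7. The periodic model is solved in Section 8 and transferred to the line in Section 9. The theorems are proved in Sections 10 and 11.

**2. Main results.** Let $\hat p_n$ be the posterior mean of $p_F$, and define

$$
K=\frac{\sqrt{\log(n\sigma)}}{\sigma},\qquad v_n^2(x)=\frac{Kp_0(x)}{\pi n},\qquad \tau^2=\frac{a-b}{2(1-a)},
$$

$$
\tilde p_n(x)=\frac1n\sum_{i=1}^n\frac{\sin K(x-X_i)}{\pi(x-X_i)}\,e^{-(x-X_i)^2/(2\sigma^2\ell^2)} .
$$

The Gaussian factor serves only to remove the influence of distant observations. Let $\mathbb S$ be the centered stationary Gaussian process with covariance function $(\sin t)/t$. Let $Z$ be standard normal and $\Theta$ uniform on $[0,2\pi]$, independently.

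THEOREM 1. *Under the assumptions of Section 1.2, the following hold in $P_0^n$-probability.*

(i) *The posterior law of $(p_F-\hat p_n)/v_n$ and the law of $\mathbb S(K\,\cdot)$, as measures on $L_2(\mathcal I)$, are at a $W_2$-distance that tends to zero.*

(ii) *There are random functions $\varphi_n$ such that, for every $t\in\mathbb R$,*

$$
\Big\|\frac{\hat p_n-\tilde p_n}{v_n}-\sqrt2\,\tau\cos\varphi_n\Big\|_2\to0,\qquad
\big\|e^{i\varphi_n(\cdot+t/K)}-e^{it}e^{i\varphi_n}\big\|_2\to0 .
$$

(iii) *The image of the uniform distribution on $\mathcal I$ under the map*

$$
x\mapsto\Big(\frac{\tilde p_n(x)-p_0(x)}{v_n(x)},\ \frac{\hat p_n(x)-\tilde p_n(x)}{v_n(x)}\Big)
$$

*converges, weakly and with its second moments, to the law of $(Z,\sqrt2\,\tau\cos\Theta)$.*

By (i) and (iii), the posterior spread matches the sampling variability of $\tilde p_n$. By (ii), the posterior is centered at $\tilde p_n$ if and only if $b=a$. In that case the theorem is a nonparametric Bernstein–von Mises theorem in the $L_2$-norm. For the classical choice $a=1/5$, $b=0$, the amplitude of the ripple is half a standard error. The constant $\tau$ depends on neither $p_0$ nor $\bar\alpha$.

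The theorem does not cover a bandwidth that is itself given a prior. Its statements are integrated over $x$, and we do not obtain a limit at a single point. The remainders in the proof tend to zero only as powers of $\log n$, so the constants need not be accurate in moderate samples.

**3. Credible sets.** Fix a level $1-\nu\in(0,1)$, and let $z$ be the upper $\nu/2$-quantile of $Z$. Let $C_n(x)$ be the equal-tailed credible interval for $p_F(x)$, and let $R_n$ be the $(1-\nu)$-quantile of $\|p_F-\hat p_n\|_2$ under the posterior. Put $V_n=KP_0(\mathcal I)/(\pi n)$. We measure the performance of the intervals by their coverage across the function, as in [16, 23].

THEOREM 2. *Under the assumptions of Section 1.2, the following hold in $P_0^n$-probability.*

(i) *The proportion of points $x\in\mathcal I$ with $p_0(x)\in C_n(x)$ tends to*

$$
\Pr\big(|Z+\sqrt2\,\tau\cos\Theta|\le z\big). \tag{3.1}
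$$

(ii) *We have $R_n^2/V_n\to1$ and $\|\hat p_n-p_0\|_2^2/V_n\to1+\tau^2$. The posterior law of $\|p_F-p_0\|_2^2/V_n$ tends to the point mass at $2+\tau^2$.*

*In particular, the ball $\{p:\|p-\hat p_n\|_2\le\varrho R_n\}$ has coverage tending to zero if $\varrho<\sqrt{1+\tau^2}$, and to one if $\varrho>\sqrt{1+\tau^2}$.*

The limit (3.1) equals $1-\nu$ if $b=a$ and decreases strictly in $\tau$. For fixed precision and nominal level $0.95$, it is about $0.935$ if $a=1/5$ and about $0.89$ if $a=1/2$, and it tends to zero as $a\to1$. The credible ball ($\varrho=1$) has coverage tending to zero whenever $b<a$.

The pointwise intervals can be repaired by taking the precision of order $1/\sigma$. By (ii), this choice also gives the smallest error among the priors considered. Part (ii) further replaces the local rate of [10], Theorem 2, for a deterministic bandwidth, by an exact asymptotic expression, without tail conditions.

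**4. The Dirichlet process on the circle.** Let $\lambda$ be the uniform probability measure on the unit circle. For a probability measure $F$ on the circle, put

$$
m_j=\int\zeta^{-j}\,dF(\zeta),\qquad C_F(z)=\int\frac{\zeta+z}{\zeta-z}\,dF(\zeta)=1+2\sum_{j\ge1}m_jz^j,\qquad \vartheta_F=\frac{C_F-1}{C_F+1}.
$$

We use the following classical facts ([21], Chapters 1 and 3). The map $F\mapsto\vartheta_F$ is a bijection onto the analytic self-maps of the unit disc that vanish at $0$. The measure $F$ consists of $N$ atoms if and only if $\vartheta_F$ is a Blaschke product of degree $N$. If $F$ has infinite support, its Schur parameters $\gamma_j$ and the measures $F^{(j)}$ are defined by $F^{(0)}=F$ and

$$
\vartheta_{F^{(j)}}(z)=z\,\frac{\gamma_j+\vartheta_{F^{(j+1)}}(z)}{1+\bar\gamma_j\vartheta_{F^{(j+1)}}(z)} . \tag{4.1}
$$

The sequence $(\gamma_j)_{j\ge0}$ determines $F$ and can be any sequence in the open disc. The number $\Delta_j=\prod_{i<j}(1-|\gamma_i|^2)$ is the minimum of $\int|Q|^2dF$ over monic polynomials $Q$ of degree $j$. Finally, $m_{j+1}-\Delta_j\gamma_j$ is a smooth function of $\gamma_0,\ldots,\gamma_{j-1}$.

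LEMMA 1. *Let $F\sim D_{c\lambda}$ for some $c>0$. Then $\gamma_0,\gamma_1,\ldots$ are i.i.d. with density $(c/\pi)(1-|\gamma|^2)^{c-1}$. Hence $F^{(k)}$ has law $D_{c\lambda}$ and is independent of $(m_1,\ldots,m_k)$, and this vector has Lebesgue density*

$$
(c/\pi)^k\,\Delta_k^{c-1}\prod_{j<k}\Delta_j^{-2} \tag{4.2}
$$

*on the set of moment vectors of infinitely supported measures.*

PROOF. Let $\zeta_1,\ldots,\zeta_N$ have density proportional to $\prod_{i<j}|\zeta_i-\zeta_j|^{2t}$ relative to $\lambda^N$, and give these points independent Dirichlet$(t,\ldots,t)$ weights. By [11], Proposition 4.2, the parameters $\gamma_0,\ldots,\gamma_{N-2}$ of the resulting measure are independent, and $\gamma_j$ has density proportional to $(1-|\gamma|^2)^{t(N-j-1)-1}$.

Take $t=c/N$. By Hadamard's inequality the product is at most $N^c$, and by Jensen's inequality its integral is at least $1$. Under $\lambda^N$, deviations of the empirical measure from $\lambda$ have exponentially small probability. Hence the empirical measure of the $\zeta_i$ tends to $\lambda$, and the weighted measure converges in law to $D_{c\lambda}$. Each $\gamma_j$ is continuous in the moments at an infinitely supported measure, which gives the first assertion. Formula (4.2) follows by a triangular change of variables. $\square$

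LEMMA 2. *Let $F$ have infinite support and satisfy $\sum_{j=1}^k|m_j|\le\epsilon\le1/4$. Let $u(z)=\sum_{j>k}m_jz^j$, and let $0<r<1$ satisfy $r^k\le1/4$.*

(i) *For $j\le k$ we have $1-2\epsilon\le\Delta_j\le1$.*

(ii) *For $|z|=r$ we have $|u(z)|\le(1+C\epsilon+Cr^k)\,r^{k+1}$.*

(iii) *If $F^{(k)}$ is within total variation distance $\eta$ of a probability measure with $N$ atoms, then there is a function $\tilde u$ with $|u-\tilde u|\lesssim\eta(1-r)^{-4}$ on $|z|=r$ and*

$$
\int\log|\tilde u(r\zeta)|\,d\lambda(\zeta)\ge(k+N)\log r+\log(1-2\epsilon).
$$

PROOF. Let $t(z)=\sum_{j=1}^km_jz^j$. The measure $F$ has the same first $k$ moments as the density $1+2\operatorname{Re}t\ge1-2\epsilon$. This gives (i).

The function $\vartheta_0=t/(1+t)$ is bounded by $2\epsilon$ on the closed disc, and

$$
u=\frac{\vartheta_F-\vartheta_0}{(1-\vartheta_F)(1-\vartheta_0)} . \tag{4.3}
$$

The numerator is bounded by $1+2\epsilon$ and vanishes to order $k+1$ at the origin. Schwarz's lemma gives (ii).

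For (iii), replace $F^{(k)}$ by the measure with $N$ atoms and apply (4.1) for $j=k-1,\ldots,0$. This produces a Blaschke product $\tilde\vartheta$ of degree $k+N$. Define $\tilde u$ by (4.3) with $\tilde\vartheta$ in place of $\vartheta_F$.

On $|z|=r$ the replacement changes $\vartheta_{F^{(k)}}$ by at most $C\eta/(1-r)$. For fixed $z$, each step (4.1) is an analytic self-map of the disc and so contracts the hyperbolic metric. All values have modulus at most $r$. Hence $|\vartheta_F-\tilde\vartheta|\lesssim\eta(1-r)^{-2}$, which gives the bound on $u-\tilde u$.

By Rouché's theorem, $\tilde\vartheta-\vartheta_0$ has $k+N$ zeros $z_i$ in the disc, and its modulus is at least $1-2\epsilon$ on the unit circle. By Jensen's formula, the mean of $\log|\tilde\vartheta-\vartheta_0|$ over $|z|=r$ is at least $\log(1-2\epsilon)+\sum_i\log\max(|z_i|,r)$. The means of $\log|1-\tilde\vartheta|$ and $\log|1-\vartheta_0|$ over this circle are zero. $\square$

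**5. Approximation results.** Choose compact intervals $\mathcal I=\mathcal I_0,\mathcal I_1,\ldots,\mathcal I_4$, each in the interior of the next, such that the assumptions hold on a neighborhood of $\mathcal I_4$. Let $\bar p_0$ be compactly supported, Hölder of order $\beta$ and equal to $p_0$ on $\mathcal I_4$.

Take a symmetric kernel whose Fourier transform is smooth, supported in $[-1,1]$ and equal to $1$ near the origin. Let $q_0$ be the convolution of $\bar p_0$ with this kernel at bandwidth $\sigma$, and define $f_0$ by $\phi_\sigma*f_0=q_0$. Then $f_0$ is also a convolution of $\bar p_0$ with a fixed Schwartz kernel at bandwidth $\sigma$. Because $\sigma^\beta\lesssim\varepsilon_n$,

$$
\|q_0-\bar p_0\|_\infty+\|q_0-\bar p_0\|_{L_2(\mathbb R)}\lesssim\varepsilon_n,\qquad \|f_0-\bar p_0\|_\infty+\sigma\|q_0'\|_\infty\lesssim n^{-\delta},\qquad \|f_0\|_1\lesssim1 . \tag{5.1}
$$

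Fix $m\ge1$. By Bernstein's inequality and a union bound, with probability tending to one, $n|(\mathbb P_n-P_0)(J)|\le\ell\sqrt{n\sigma\ell^m}$ for all intervals $J\subset\mathcal I_4$ of length at most $\sigma\ell^m$. Partial integration and (5.1) then give, for all such $J$ and all Lipschitz functions $h$ on $J$,

$$
\Big|n\int_Jh\,d(\mathbb P_n-q_0)\Big|\le\ell^{2m+2}\varepsilon_n^{-1}\big(\|h\|_\infty+\sigma\|h'\|_\infty\big). \tag{5.2}
$$

We assume from now on that the data satisfy (5.2) for the finitely many values of $m$ used below.

The next lemma shows that multiplication by a slowly varying function nearly commutes with the kernel. Throughout, $w=\sigma\ell^8$.

LEMMA 3. *Let $\mu$ be a signed measure of total variation at most $n$. Let $g=\phi_\sigma*\mu$ and $g^*(x)=n^{-1}+\sup_{|x'-x|\le\sigma\ell}|g(x')|$. Then, for complex $z$ with $|z-x|\le\sigma/\ell$,*

$$
|g(z)-g(x)|\lesssim g^*(x)\,\ell\,|z-x|/\sigma . \tag{5.3}
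$$

*If $\chi=e^{-(\cdot-x_0)^2/2w^2}$, or $\chi=1_J*\phi_w$ for an interval $J\subset\mathcal I_4$, then*

$$
\phi_\sigma*(\chi\mu)=(\phi_\sigma*\chi)\big(g+O(\ell^{-6}g^*)\big)+O(n^{-\infty}). \tag{5.4}
$$

PROOF. The function $g$ is entire, with $|g(x+iy)|\le n^2e^{y^2/2\sigma^2}$. The function $g(z)e^{-(z-x)^2/\sigma^2}$ is bounded by $g^*(x)$ on the real line and by $Cn^3g^*(x)$ on the lines $|\operatorname{Im}z|=\sigma$. By the three lines theorem, $|g(z)|\lesssim g^*(x)$ for $|z-x|\le2\sigma/\ell$. Cauchy's estimate gives (5.3).

For Gaussian $\chi$, take $x_0=0$ and put $\rho^2=w^2/(w^2+\sigma^2)$. Completing the square yields

$$
\phi_\sigma*(\chi\mu)(x)=(\phi_\sigma*\chi)(x)\ \mathrm E\,g\big(\rho^2x+i\sigma\sqrt{1-\rho^2}\,Z\big).
$$

The cases $|x|>w\ell$ and $|Z|>\ell$ contribute $O(n^{-\infty})$. Otherwise the argument of $g$ is within $2\sigma\ell^{-7}$ of $x$, and (5.3) applies. The second type of $\chi$ is obtained by integrating over $x_0\in J$. $\square$

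**6. Prior estimates.** Let $\Gamma$ be the law of the gamma process with shape measure $\alpha$ and rate $1$. Under $\Gamma$, the restrictions of $G$ to disjoint sets are independent, and $F=G/G(\mathbb R)$ has law $D_\alpha$ and is independent of $G(\mathbb R)$.

LEMMA 4. *Fix $m\ge1$ and $C_0>0$. Let $J\subset\mathcal I_4$ be an interval with length between $\sigma$ and $\sigma\ell^m$, and let $G^*$ be a measure on $J$ of mass at most $4$. Then*

$$
\Gamma\big(\|\phi_\sigma*(G|_J-G^*)\|_\infty+|G(J)-G^*(J)|\le n^{-C_0}\big)\ge\exp(-C\ell^{m+2}).
$$

PROOF. By Lemma 2 of [10], we may replace $G^*$ by a measure on $J$ with the same mass and $O(\ell^{m+1})$ atoms, at the cost of an error $n^{-C_0-1}$. Let $C_1$ be large and divide $J$ into equal cells of length about $n^{-C_1}$. It suffices that $G$ exceeds $G^*$ by an amount in $[0,n^{-C_1}]$ on each cell that contains an atom, and also on the union of the other cells.

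These events are independent. Each event of the first kind has probability at least $n^{-C}$. The last has probability at least $e^{-C\ell^{m+1}}$, because $\alpha(J)\lesssim c\sigma\ell^m\lesssim\ell^m$. $\square$

**7. A uniform bound on the posterior.** Give $G$ and latent means $\theta_1,\ldots,\theta_n$ the joint law proportional to

$$
e^{-nG(\mathbb R)}\prod_{i=1}^n\phi_\sigma(X_i-\theta_i)\,G(d\theta_i)\,d\Gamma(G).
$$

Then $F=G/G(\mathbb R)$ and the $\theta_i$ follow their posterior distribution, and $G(\mathbb R)$ is an independent gamma variable with shape $n+c$ and rate $n+1$. In particular, $G(\mathbb R)=1+o(\varepsilon_n)$ with probability $1-O(n^{-\infty})$.

We first show that the latent means are close to the observations, by the urn argument of [10], Lemma 11. Given the other means, $\theta_i$ has law proportional to $\phi_\sigma(X_i-\theta)(\alpha+\sum_{j\ne i}\delta_{\theta_j})(d\theta)$. Let $1\le t\le\ell$, and suppose that $|\theta-X_i|>t\sigma$ and that $\theta$ or $X_i$ belongs to $\mathcal I_3$. Then $\phi_\sigma(X_i-\theta)\lesssim e^{-t^2/2}\phi_\sigma(X_i-\theta')$ for all $\theta'\in\mathcal I_4$ within distance $\sigma$ of the point of $\mathcal I_4$ nearest to $X_i$. These $\theta'$ have $\alpha$-measure at least of order $\sigma$. Therefore,

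$$
\Pr\big(|\theta_i-X_i|>t\sigma\text{ and }\{\theta_i,X_i\}\cap\mathcal I_3\ne\varnothing\text{ for some }i\big)\lesssim n^3e^{-t^2/2}. \tag{7.1}
$$

Let $\Pi^*$ be the law of $G$ conditioned on the complement of this event for $t=\ell$. The conditioning changes probabilities by $O(n^{-\infty})$. The density of $\Pi^*$ relative to $\Gamma$ is proportional to $e^{\mathcal L(G)}$, where

$$
\mathcal L(G)=\sum_{i=1}^n\log\int\tilde\phi(X_i,\theta)\,dG(\theta)-nG(\mathbb R).
$$

Here $\tilde\phi(x,\theta)$ is $\phi_\sigma(x-\theta)$, set to zero if $|x-\theta|>\sigma\ell$ and $x$ or $\theta$ lies in $\mathcal I_3$. Thus a change of $G$ on an interval inside $\mathcal I_2$ affects only the observations within distance $\sigma\ell$ of that interval. For these observations the integral is $p_G(X_i)+O(n^{-\infty})$, provided $G$ has bounded mass.

Write $\mu=G-f_0$ and $g=\phi_\sigma*\mu=p_G-q_0$. Put $A=28$ and $M=\ell^A\varepsilon_n$.

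LEMMA 5. *For large $n$, the set $\mathcal G=\{G:G(\mathbb R)\le2,\ |g|\le M\text{ on }\mathcal I_1\}$ satisfies $\Pi^*(\mathcal G)\ge1-n^{-5}$.*

PROOF. Given the latent means, $G$ is a gamma process with shape $\alpha+\sum_i\delta_{\theta_i}$ and rate $n+1$. Apply (7.1) with $t^2=20\ell$, and use (5.2) to count observations. Outside an event of probability $O(n^{-7})$, every interval of length $4t\sigma$ centered in $\mathcal I_2$ then has $G$-mass of order $t\sigma$. Hence

$$
G(\mathbb R)\le2,\qquad n^{-100}\le p_G\le\ell\quad\text{on }\mathcal I_2. \tag{7.2}
$$

Next we show that $G$ nearly maximizes $\mathcal L$ under local changes. Fix an interval $J$ of length $\sigma\ell^{10}$ well inside $\mathcal I_2$, and let $\mathcal Z_J$ be the integral of $e^{\mathcal L}$ over $G|_J$ relative to $\Gamma$, with $G$ held fixed outside $J$. The event $\mathcal L(G)<\log\mathcal Z_J-\ell^2$ has $\Pi^*$-probability at most $e^{-\ell^2}$. Let $G'$ agree with $G$ outside $J$ and satisfy $G'(\mathbb R)\le4$ and $p_{G'}\ge n^{-101}$ on $\mathcal I_2$. By Lemma 4, $\log\mathcal Z_J\ge\mathcal L(G')-C\ell^{12}$. Take a union over at most $n$ overlapping intervals $J$. Outside an event of probability $O(n^{-\infty})$, we obtain

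$$
\mathcal L(G')-\mathcal L(G)\le\ell^{13} \tag{7.3}
$$

for all such $G'$ that differ from $G$ only on an interval of length $2w\ell$ near $\mathcal I_1$.

Assume (7.2) and (7.3). Let $x_1$ be within distance $w\ell^3$ of $\mathcal I_1$, with $M_1=|g(x_1)|>M$. We claim that $|g|$ exceeds $2M_1$ at some point within distance $3w\ell$ of $x_1$. Starting from a point of $\mathcal I_1$, the claim could be applied $O(\ell)$ times to contradict (7.2). So it proves the lemma.

Suppose that the claim fails. Let $\chi$ be $e^{-(\cdot-x_1)^2/2w^2}$, truncated to $|x-x_1|\le w\ell$. With $t=\ell^{-3}$, put

$$
G'=G-t\chi\mu=(1-t\chi)G+t\chi f_0 .
$$

This is a positive measure to which (7.3) applies. Let $J=[x_1-2w\ell,x_1+2w\ell]$ and $\bar\chi=\phi_\sigma*\chi$. By Lemma 3, on $J$,

$$
\eta:=p_{G'}-p_G=-t\bar\chi(g+\epsilon)+O(n^{-\infty}),\qquad|\epsilon|\lesssim\ell^{-6}M_1 .
$$

Let $q_*$ be the minimum of $q_0$ on $\mathcal I_2$, and put $d=\max(p_{G'},q_*/2)$ and $h=\eta/d$. We have $\eta=o(1)$ and $\epsilon=o(1)$. So wherever $p_{G'}<q_*/2$, the sum $g+\epsilon$ is negative, and hence $\eta\ge-O(n^{-\infty})$. Consequently,

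$$
\log(p_{G'}/p_G)\ge\eta/p_{G'}\ge h-O(n^{-\infty})\qquad\text{on }J.
$$

By (5.3), $\|h\|_\infty+\sigma\|h'\|_\infty\lesssim M_1$ on $J$. Thus (5.2) gives

$$
\mathcal L(G')-\mathcal L(G)\ge n\int_J\frac{-\eta\,(d-q_0)}{d}\,dx-C\ell^{22}M_1/\varepsilon_n .
$$

Now $d-q_0=g^\dagger+O(|\eta|)$, where $g^\dagger=\max(g,q_*/2-q_0)$ has the sign of $g$ and satisfies $|g|/2\le|g^\dagger|\le|g|$. Up to $O(n^{-\infty})$, the integrand is therefore at least $t\bar\chi(g^2/4-C\epsilon^2)/d$, where $q_*/2\le d\le2\ell$.

By (5.3), $\int_J\bar\chi g^2\gtrsim M_1^2\sigma/\ell$, whereas $\int_J\bar\chi\epsilon^2\lesssim M_1^2\sigma\ell^{-4}$. Hence

$$
\mathcal L(G')-\mathcal L(G)\ge\delta\ell^{-5}(M_1/\varepsilon_n)^2-C\ell^{22}M_1/\varepsilon_n .
$$

Because $M_1/\varepsilon_n>\ell^{28}$, this contradicts (7.3). $\square$

**8. A periodic model.** Put $B=2A+31$ and partition $\mathcal I$ into windows of equal length $T\sim\sigma\ell^B$. Fix a window $I$, and let $p_I$ be the value of $p_0$ at its midpoint. All estimates below are uniform in $I$.

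Identify $I$ with the unit circle through $e_1$, where $e_j(x)=e^{2\pi ijx/T}$. We write $\|\cdot\|$ for the norms of $L_2(\lambda)$ and of square summable sequences. For a real function $h$ on $I$, define

$$
y_j(h)=\Big(\frac n{p_IT}\Big)^{1/2}\int_Ih\,\bar e_j\,dx,\qquad \xi_j=\Big(\frac n{p_IT}\Big)^{1/2}\int_I\bar e_j\,d(\mathbb P_n-q_0),
$$

$$
\mathcal Q(h)=\frac n{p_I}\int_Ih\,d(\mathbb P_n-q_0)-\frac n{2p_I}\int_Ih^2\,dx .
$$

For smooth periodic $h$, we have $\mathcal Q(h)=\sum_{j\in\mathbb Z}(\bar\xi_jy_j-|y_j|^2/2)$.

Put $\kappa=KT/(2\pi)$, $\varsigma=2\pi\sigma/T$ and $s_j=np_ITe^{-\varsigma^2j^2}$. Let $k$ be the largest integer with $s_k\ge\ell^{2A+2B+1}$, and set

$$
L=\frac1{2\varsigma^2k},\qquad r=e^{-1/(2L)},\qquad D=\lfloor L\ell^{1/3}\rfloor .
$$

Because $\varsigma^2\kappa^2=\log(n\sigma)$, we have $s_k\sim\ell^{2A+2B+1}$ and

$$
k\sim\kappa\asymp\ell^{B+1/2},\qquad L\sim\frac{\kappa}{2(1-a)\ell},\qquad D=o(\kappa),\qquad\varsigma D\to0,\qquad n^{-1}\le r^k\le n^{-\delta}. \tag{8.1}
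$$

Furthermore,

$$
s_j^{1/2}=s_k^{1/2}\,r^{j-k}\,e^{-\varsigma^2(j-k)^2/2}. \tag{8.2}
$$

By [13], on a suitable probability space the uniform empirical process is within $O_P(\ell/\sqrt n)$ of a Brownian bridge in the supremum norm. Partial integration and the Hölder continuity of $p_0$ then show that there is a white noise $W$ such that, with probability tending to one, for all windows and all $|j|\le2\kappa$,

$$
\xi_j=\zeta_j+y_j(p_0-q_0)+O(n^{-\delta}),\qquad\zeta_j=T^{-1/2}\int_I\bar e_j\,dW .
$$

By (5.1), the function with Fourier coefficients $y_j(p_0-q_0)$ is bounded by $C\ell^{B/2}$. Its partial sum of order $k$ is larger by at most a factor $C\log k$. Gaussian tail bounds now show that, with probability tending to one, for all windows,

$$
\sum_{|j|\le k}|\xi_j-\zeta_j|^2+\sum_{k<j\le k+D}|\xi_j|^2=o(\kappa),\qquad\sum_{|j|\le k}|\zeta_j|^2\sim2\kappa,\qquad\Big\|\sum_{|j|\le k}\xi_je_j\Big\|_\infty\le\ell^{B/2+1}. \tag{8.3}
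$$

We assume (8.3) from now on. By (5.2) we also have $|\xi_j|\le\ell^C(1+|j|)$ for every $j$.

We split a sequence $y=y(h)$ into a low-frequency part and a band,

$$
Y=(y_j)_{|j|\le k},\qquad U=\sum_{k<j\le k+D}y_je_j .
$$

The vector $Y$ lies in a Euclidean space of real dimension $2k+1$. Let $\mathcal N_I$ be the standard normal law on this space, shifted to have mean $\xi=(\xi_j)_{|j|\le k}$. For a $1$-Lipschitz function $\psi$ on the same space, put

$$
\Psi(y)=\Big|\psi(Y)-\int\psi\,d\mathcal N_I\Big|+\big\|\,|U|-\tau\sqrt\kappa\,\big\|+\Big(\sum_{j>k+D}|y_j|^2\Big)^{1/2}.
$$

This is a $3$-Lipschitz function of $y$.

For a measure $G$ on $I$, let $g^\circ$ be the convolution of $\phi_\sigma$ with the periodic extension of $(G-f_0)|_I$. Define

$$
\mathcal C_t=\{G:\|g^\circ\|_\infty\le t\},\qquad\mathcal Z(\mathcal A)=\int_{\mathcal A}e^{\mathcal Q(g^\circ)}\,d\Gamma(G|_I).
$$

LEMMA 6. *For every $\epsilon>0$ and all large $n$, uniformly in $I$ and $\psi$,*

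$$
\mathcal Z\big(\mathcal C_{6M}\cap\{\Psi(y(g^\circ))>\epsilon\sqrt\kappa\}\big)\le e^{-\ell^B}\mathcal Z(\mathcal C_M).
$$

PROOF. We first reduce to a uniform shape measure. Compare $\alpha|_I$ with the uniform measure on $I$ of the same total mass

$$
c'=\alpha(I)\asymp n^{b-a}\ell^B .
$$

Under either, the atoms of weight above $n^{-10}$ form a Poisson process, with the same expected number $O(\ell^{B+1})$ of points. For small $\delta$, the ratio of the two intensities is $1+O(n^{-2\delta})$. Outside an event of probability $2e^{-n^\delta}$ there are at most $n^\delta$ such atoms, and the remaining atoms have total weight at most $n^{-5}$. The likelihood ratio of the two Poisson processes is then $1+o(1)$, and the small atoms change $g^\circ$ by at most $n^{-4}$ and $\mathcal Q$ by $o(1)$.

The exceptional event is negligible, because $|\mathcal Q|\le\ell^C$ on $\mathcal C_{7M}$ by (5.2) and (5.3), whereas $\mathcal Z(\mathcal C_{M/2})\ge e^{-\ell^C}$ by Lemma 4 with $G^*=f_0|_I$. It therefore suffices to prove, for the uniform shape measure and every $\epsilon>0$, that

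$$
\mathcal Z\big(\mathcal C_{7M}\cap\{\Psi>\epsilon\sqrt\kappa\}\big)\le e^{-\epsilon^2\kappa/20}\,\mathcal Z(\mathcal C_{M/2}). \tag{8.4}
$$

*Expansion of the integrand.* Write $G=p_IT\,m_0F$, where $F\sim D_{c'\lambda}$ has moments $m_1,m_2,\ldots$, and $m_0$ is an independent gamma variable with shape $c'$ and rate $p_IT$. The coefficients of $g^\circ$ are

$$
y_0=s_0^{1/2}\big(m_0-1+O(n^{-\delta})\big),\qquad y_j=s_j^{1/2}\big(m_0m_j+O(n^{-\delta})\big)\quad(j\ge1),
$$

where the remainders are deterministic and come from $f_0$.

On $\mathcal C_{7M}$ we have $\|Y\|^2\lesssim\ell^{2A+B}$. By the Cauchy–Schwarz inequality and the choice of $k$, this bound implies

$$
m_0=1+O(n^{-\delta}),\qquad\sum_{j=1}^k|m_j|\lesssim\ell^{-1/4}.
$$

Note that $c'=o(\kappa)$. By (4.2) and Lemma 2(i), the prior density of $Y$ on the region $\|Y\|^2\lesssim\ell^{2A+B}$ is $\pi_0e^{o(\kappa)}$, for a constant $\pi_0$ that does not depend on $Y$. Put $\mathcal Z_0=\pi_0(2\pi)^{k+1/2}e^{\|\xi\|^2/2}$.

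Let $u$ be as in Lemma 2, and put $V=m_0s_k^{1/2}r^{-k}u(re_1)$. We have $|m_j|\le1$, and $r^D$ is smaller than every power of $1/\ell$. Hence (8.1) and (8.2) give

$$
\sum_{j>k+D}(1+|\xi_j|)|y_j|=o(1),\qquad\|U-V\|=o(\|U\|+1). \tag{8.5}
$$

Together with (8.3), this yields

$$
\mathcal Q(g^\circ)=\tfrac12\|\xi\|^2-\tfrac12\|Y-\xi\|^2-\|U\|^2+o(\|U\|^2+\kappa). \tag{8.6}
$$

Put $\Lambda=(a-b)\ell-2\log\ell$ if $b<a$, and $\Lambda=1$ if $b=a$. Define

$$
H=L\Lambda,\qquad\Phi=H+H\log(s_k/H),\qquad\mathcal D=\big\|\,|U|-\tau\sqrt\kappa\,\big\|^2 .
$$

By (8.1), $H=\tau^2\kappa+o(\kappa)$ and $\log(s_k/H)=O(\log\ell)$. Also $\|U\|^2\le2\mathcal D+2\tau^2\kappa$.

*Upper bound.* Suppose first that $b<a$. By Lemma 1, $F^{(k)}$ has law $D_{c'\lambda}$ and is independent of $Y$. Let $N$ be the number of terms of its stick-breaking representation that are needed to leave a remaining mass of at most $n^{-5}$. Then $N-1$ is Poisson with mean $5c'\ell$, so that

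$$
\log\mathrm Ee^{\Lambda N}\le\Lambda+5c'\ell e^{\Lambda}\lesssim\ell^{B-1}=o(\kappa). \tag{8.7}
$$

By Lemma 2(iii) and (8.1), there is a function $\tilde V$ with $\|V-\tilde V\|_\infty=o(1)$ and

$$
\int\log|\tilde V|^2\,d\lambda\ge\log s_k-N/L-o(1).
$$

Multiply this by $H=L\Lambda$ and use the inequality $x-1-\log x\ge(\sqrt x-1)^2$. We obtain

$$
\begin{aligned}
\|\tilde V\|^2+\Lambda N&\ge\Phi+\int\Big(|\tilde V|^2-H-H\log\frac{|\tilde V|^2}H\Big)d\lambda-o(\kappa)\\
&\ge\Phi+\big\|\,|\tilde V|-\sqrt H\,\big\|^2-o(\kappa).
\end{aligned}
$$

By (8.5), we may replace $\tilde V$ by $U$ and $\sqrt H$ by $\tau\sqrt\kappa$, at the cost of an error $o(\mathcal D+\kappa)$. Thus (8.6) gives, on $\mathcal C_{7M}$,

$$
\mathcal Q(g^\circ)\le\tfrac12\|\xi\|^2-\tfrac12\|Y-\xi\|^2-\Phi+\Lambda N-\tfrac12\mathcal D+o(\kappa).
$$

If $b=a$, then $\Phi=o(\kappa)$ and $\mathcal D=\|U\|^2$, and the same inequality holds with $N=0$ directly by (8.6). We integrate, using (8.7) and the independence of $N$ and $Y$. For every Borel set $\mathcal B$ and every $t\ge0$, this gives

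$$
\mathcal Z\big(\mathcal C_{7M}\cap\{Y\in\mathcal B,\ \mathcal D\ge t\}\big)\le\mathcal Z_0\,e^{-\Phi-t/2+o(\kappa)}\,\mathcal N_I(\mathcal B). \tag{8.8}
$$

*Lower bound.* Let $k'=k+\lceil L\log(s_k/H)\rceil$. Then $k'-k=O(L\log\ell)$ and $s_{k'}\sim H$. Consider the event that

$$
\Big\|\sum_{|j|\le k}y_je_j\Big\|_\infty\le2\ell^{B/2+1},\qquad|y_j|\le1/\kappa\quad(k<j\le k'). \tag{8.9}
$$

By (8.3), the first condition has $\mathcal N_I$-probability tending to one. The second confines each $m_j$ to a disc of radius at least $\ell^{-C}$.

On the event (8.9) we have $\sum_{j=1}^{k'}|m_j|=o(1)$. By (4.2) and Lemma 2(i), the conditional density of $(m_{k+1},\ldots,m_{k'})$ given $Y$ is therefore $(c'/\pi)^{k'-k}e^{o(\kappa)}$ there. Because $\log(1/c')=\Lambda+O(\log\ell)$, the second condition has conditional probability at least

$$
\exp\big(-(k'-k)(\Lambda+C\log\ell)-o(\kappa)\big)=\exp\big(-H\log(s_k/H)-o(\kappa)\big).
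$$

By Lemma 2(ii), applied with $k'$, the function $m_0s_k^{1/2}\sum_{j>k'}r^{j-k}m_je_j$ is bounded by $(1+o(1))\sqrt H$. By (8.2), the function $\sum_{j>k'}y_je_j$ arises from it, up to $o(1)$, by multiplying by $\bar e_k$, convolving with a wrapped normal density and multiplying by $e_k$. So it obeys the same bound.

It follows that the event (8.9) is contained in $\mathcal C_{M/2}$, and that $\|U\|^2\le H+o(\kappa)$ on it. By (8.6),

$$
\mathcal Z(\mathcal C_{M/2})\ge\mathcal Z_0\,e^{-\Phi-o(\kappa)}. \tag{8.10}
$$

Finally, the third term of $\Psi$ is $o(1)$ by (8.5). If $\Psi>\epsilon\sqrt\kappa$, then one of the first two terms exceeds $\epsilon\sqrt\kappa/3$. For the first term this event has $\mathcal N_I$-probability at most $2e^{-\epsilon^2\kappa/18}$, by Gaussian concentration. For the second it means that $\mathcal D>\epsilon^2\kappa/9$. Hence (8.4) follows from (8.8) and (8.10). $\square$

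**9. Transfer to the line.** For $i=1,\ldots,4$, let $I^i$ be the set of points of $I$ at distance at least $i\sigma\ell^{10}$ from its endpoints. Let $\chi_I$ be $1_{I^2}*\phi_w$, modified by $O(n^{-\infty})$ so that it equals $1$ on $I^3$ and $0$ outside $I^1$.

For a measure $G$ on the line, let $y^I$ be the coefficient sequence of the function $1_{I^4}\,\phi_\sigma*(\mu|_I)$. It depends on $G|_I$ only. On $\mathcal G$,

$$
\|y^I-y(g)\|^2+\|y^I-y(\chi_Ig)\|^2\lesssim\ell^{2A+10}=o(\kappa). \tag{9.1}
$$

LEMMA 7. *For every $\epsilon>0$ and all large $n$, uniformly in $I$, $\psi$ and the restriction of $G$ to $\mathbb R\setminus I$,*

$$
\Pi^*\big(\mathcal G\cap\{\Psi(y^I)>\epsilon\sqrt\kappa\}\ \big|\ G|_{\mathbb R\setminus I}\big)\le n^{-6}.
$$

PROOF. Suppose that $G$ has bounded mass and that $|g|\le6M$ on a neighborhood of $I$ of width $\sigma\ell$. A second-order Taylor expansion, together with (5.1)–(5.3), gives

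$$
\sum_{i:X_i\in I}\log\frac{p_G}{q_0}(X_i)-n\int_Ig\,dx=\mathcal Q(g)+o(1).
$$

Indeed, each remainder is a power of $\ell$ times $\varepsilon_n$ or $n^{-\delta}$. Hence, if two such measures agree outside $I^1$, their values of $\mathcal L$ and of $\mathcal Q(g)$ have the same difference, up to $o(1)$.

Take a measure $G\in\mathcal G$ on the line with $\Psi(y^I)>\epsilon\sqrt\kappa$, and a measure $G'\in\mathcal C_M$ on $I$. Form

$$
\bar G=(1-\chi_I)G+\chi_IG',\qquad\bar G'=(1-\chi_I)G'+\chi_IG .
$$

This exchanges the two measures on $I^3$ and leaves them unchanged outside $I^1$. Apply (5.4) to $G-f_0$ and to three periods of the periodic extension of $G'-f_0$. It shows that the functions $g$ of $\bar G$ and $g^\circ$ of $\bar G'$ are bounded by $5M$ near $I$.

On $I^4$, the functions $g$ and $g^\circ$ are exchanged, up to $O(n^{-\infty})$. By (5.2) and (5.3), the set $I\setminus I^4$ contributes $O(\ell^{2A+25})$ to each value of $\mathcal Q$. Therefore:

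- the sum of $\mathcal L$ at the first measure and $\mathcal Q(g^\circ)$ at the second changes by $O(\ell^{2A+25})$;
- the measure $\bar G'$ belongs to the set $\mathcal A=\mathcal C_{6M}\cap\{\Psi(y(g^\circ))>\epsilon\sqrt\kappa/2\}$.

Both conclusions persist if the restrictions of $\bar G$ and $\bar G'$ to $R=I^1\setminus I^3$ are replaced by approximations as in Lemma 4, with $C_0=3$. These approximations have prior probability at least $e^{-C\ell^{13}}$.

Now fix the restrictions of $G$ and $G'$ to the complement of $R$, and integrate $e^{\mathcal L+\mathcal Q}$ over the restrictions to $R$ for which the pair is as above. The preceding paragraph shows that the result is at most $e^{\ell^{B-1}}$ times the integral of $e^{\mathcal L+\mathcal Q}1_{\mathcal A}$ over the restrictions to $R$, computed after the restrictions to $I^3$ have been exchanged.

This exchange preserves the product of the two priors. Integrating over the remaining parts of the two measures in $I$, with $G$ fixed outside $I$, gives

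$$
\mathcal Z(\mathcal C_M)\int_{\mathcal G\cap\{\Psi(y^I)>\epsilon\sqrt\kappa\}}e^{\mathcal L}\,d\Gamma(G|_I)\le e^{\ell^{B-1}}\,\mathcal Z(\mathcal A)\int e^{\mathcal L}\,d\Gamma(G|_I).
$$

The assertion now follows from Lemma 6. $\square$

Apply Lemma 7 with $\psi(Y)=\|Y-\xi\|$ to all windows, of which there are at most $n$. By Lemma 5, (8.3) and (9.1), there is a constant $C_2$ such that the deterministic set

$$
\mathcal F=\Big\{F:\ \sup_{\mathcal I}|p_F-q_0|\le2M,\ \ \|p_F-q_0\|_2^2\le C_2K/n\Big\}
$$

has posterior probability $1-O(n^{-5})$. Because $p_F\le1/\sigma\le n$, events of posterior probability $O(n^{-5})$ do not affect posterior means and second moments on the scale $K/n$.

Lemma 7 determines the modulus of the band $U$. The next lemma shows that the posterior does not average over its phase. Define an operator $S$ on $L_2(\mathcal I)$ as follows: on each window, $Sh$ is the orthogonal projection of $\chi_Ih$ onto the span of the $e_j$ with $k<|j|\le k+D$. It extends to measures in the obvious way.

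LEMMA 8. *The posterior mean of $\|S(p_F-\hat p_n)\|_2^2$ is $o_P(K/n)$.*

PROOF. We may restrict the prior to $\mathcal F$. For this fixed restricted prior, let $\mathrm E_n$ denote the posterior expectation given $n$ observations, and put $\bar p_n=\mathrm E_np_F$. Define $\bar p_{n+1}$ in the same way from $n+1$ observations and the same prior. By Bayes' formula,

$$
\bar p_{n+1}=\bar p_n+\frac{\mathrm E_n\big[(p_F-\bar p_n)\,(p_F-\bar p_n)(X_{n+1})\big]}{\bar p_n(X_{n+1})}.
$$

Apply $S$, take the inner product with $S\delta_{X_{n+1}}$, and take the expectation under $P_0^{n+1}$. Using exchangeability on the left side, we obtain

$$
\mathrm E\langle S\bar p_{n+1},S\mathbb P_{n+1}\rangle=\mathrm E\langle S\bar p_n,Sp_0\rangle+\mathrm E\,\mathrm E_n\Big\langle S(p_F-\bar p_n),\ S\Big(\frac{p_0}{\bar p_n}(p_F-\bar p_n)\Big)\Big\rangle . \tag{9.2}
$$

The Fourier transform of $q_0$ is supported in $[-1/\sigma,1/\sigma]$, and $K\sigma\to\infty$. Hence $\|Sq_0\|_2=O(n^{-\infty})$. By (5.1), $\|Sp_0\|_2^2\lesssim\varepsilon_n^2=o(K/n)$. By the definition of $\mathcal F$, both $\|S\bar p_n\|_2^2$ and $\|S\bar p_{n+1}\|_2^2$ are $O(K/n)$.

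The operator $S$ is a contraction of rank $o(K)$, so that $\mathrm E\|S(\mathbb P_{n+1}-P_0)\|_2^2=o(K/n)$. By the Cauchy–Schwarz inequality, the left side of (9.2) and the first term on the right are $o(K/n)$. In the last term, $p_0/\bar p_n=1+O(M)$ on $\mathcal I$. This term therefore equals $\mathrm E\,\mathrm E_n\|S(p_F-\bar p_n)\|_2^2+o(K/n)$. $\square$

**10. Proof of Theorem 1.** We first couple the low-frequency parts on all windows with independent normal vectors. Let $Y_I$ be the low-frequency part of $y^I$, replaced by zero if $\|y^I\|>\ell^{A+B}$. This replacement does not occur on $\mathcal G$.

Let $\eta_I$ be the conditional probability of $\mathcal G^c$ given $G|_{\mathbb R\setminus I}$. By Lemma 7 and Kantorovich duality, the $W_1$-distance between the conditional law of $Y_I$ and $\mathcal N_I$ is at most $\epsilon\sqrt\kappa+\ell^C(\eta_I+n^{-6})$. Take $\psi(Y)=\|Y-\xi\|$ in Lemma 7. This shows that, for small $\epsilon$, both laws put all but mass $\eta_I+n^{-6}$ in the ball of radius $2\sqrt\kappa$ around $\xi$. The squared $W_2$-distance is therefore at most $C\epsilon\kappa+\ell^C(\eta_I+n^{-6})$. By Lemma 5, its expectation under $\Pi^*$ is $o(\kappa)$.

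By convexity, the same is true if we condition only on the restriction of $G$ to the windows to the left of $I$. We couple optimally, window by window from left to right. Because $Y_I$ is a function of $G|_I$, this produces independent vectors with laws $\mathcal N_I$, each at mean square distance $o(\kappa)$ from $Y_I$. We may write them as $\xi+\zeta'$, where the $\zeta_j'$ are the Fourier coefficients on $I$ of a white noise $W'$ that is independent of the data.

Let $U_I$ be the band of $y(\chi_I(p_F-q_0))$, and let $\bar U_I$ be its posterior mean. By Lemma 7 and (9.1), $\|\,|U_I|-\tau\sqrt\kappa\|^2$ has posterior mean $o(\kappa)$, and the frequencies beyond $k+D$ are negligible in the same sense. By Lemma 8, the average over the windows of the posterior mean of $\|U_I-\bar U_I\|^2$ is $o_P(\kappa)$. In particular,

$$
\text{the average over the windows of }\big\|\,|\bar U_I|-\tau\sqrt\kappa\,\big\|^2\text{ is }o_P(\kappa). \tag{10.1}
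$$

On the window $I$ we have $h/v_n=(1+o(1))(2\kappa)^{-1/2}\sum_jy_j(h)e_j$. Define three functions on $\mathcal I$, window by window, by

$$
\Xi=\frac1{\sqrt{2\kappa}}\sum_{|j|\le k}\xi_je_j,\qquad\Xi'=\frac1{\sqrt{2\kappa}}\sum_{|j|\le k}\zeta_j'e_j,\qquad\Upsilon=\frac{2\operatorname{Re}\bar U_I}{\sqrt{2\kappa}} .
$$

We have shown that, under the coupling and given the data,

$$
\mathrm E\Big\|\frac{p_F-q_0}{v_n}-\Xi-\Upsilon-\Xi'\Big\|_2^2=o_P(1). \tag{10.2}
$$

Because $\Xi'$ has mean zero, it follows that $(\hat p_n-q_0)/v_n=\Xi+\Upsilon+o_P(1)$ in $L_2(\mathcal I)$.

It remains to identify the three terms. For $x\in I$, consider the following kernels as functions of $x'$:

- the Dirichlet kernel $1_I(x')\,T^{-1}\sum_{|j|\le k}e_j(x-x')$;
- the sinc kernel $\sin K(x-x')/(\pi(x-x'))$;
- the kernel of $\tilde p_n$.

All have squared $L_2(\mathbb R)$-norm $O(K)$. Because $k\sim\kappa$, their squared distances are $o(K)$, uniformly for $x\in I^1$. Integrating the first two against $\sqrt{\pi/K}\,dW'$ gives $\Xi'$ and a version of $\mathbb S(K\,\cdot)$. Hence these processes are close in mean square, and (i) follows from (10.2).

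The same comparison shows that the centered parts of $\Xi$ and $(\tilde p_n-q_0)/v_n$ differ by $o_P(1)$ in $L_2(\mathcal I)$. Their expectations are also negligible, as follows. The kernel of $\tilde p_n$ has a Fourier transform with values in $[0,1]$, equal to $1-O(n^{-\infty})$ on $[-1/\sigma,1/\sigma]$. The kernel is $O(n^{-\infty})$ at any fixed distance from the origin. By (5.1), both expectations therefore have norm of order $\varepsilon_n\sqrt{n/K}=o(1)$, and so does $(p_0-q_0)/v_n$. We conclude that, in $L_2(\mathcal I)$,

$$
\frac{\tilde p_n-p_0}{v_n}=\Xi+o_P(1),\qquad\frac{\hat p_n-\tilde p_n}{v_n}=\Upsilon+o_P(1). \tag{10.3}
$$

If $\tau=0$, take $\varphi_n(x)=Kx$. Otherwise let $\varphi_n$ be the argument of $\bar U_I$ on each window, extended arbitrarily outside $\mathcal I$. By (10.1), $\Upsilon=\sqrt2\,\tau\cos\varphi_n+o_P(1)$. A cyclic shift of a window by $t/K$ multiplies $e_j$ by $e^{ijt/\kappa}$, which is $e^{it}+o(1)$ throughout the band. The cyclic and ordinary shifts differ on a vanishing fraction of each window. This proves (ii).

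By (ii), for every integer $j\ne0$ and every $t$,

$$
(1-e^{ijt})\int_{\mathcal I}e^{ij\varphi_n}\,dx=o_P(1).
$$

So $\varphi_n$ is asymptotically equidistributed modulo $2\pi$. This gives the limit law of $\Upsilon$.

To obtain the joint law, let $\omega$ be a bounded Lipschitz function on $\mathbb R^2$. For a fixed real function $\rho\in L_2(\lambda)$, consider

$$
\int\omega\Big(\frac1{\sqrt{2\kappa}}\sum_{|j|\le k}\zeta_je_j,\ \rho\Big)d\lambda .
$$

This is a Lipschitz function of $(\zeta_j)$ with constant $O(\kappa^{-1/2})$, and its mean is $\int\mathrm E\,\omega(Z,\rho)\,d\lambda+o(1)$. It deviates from its mean by more than $\epsilon$ with probability at most $2e^{-\delta\epsilon^2\kappa}$.

The restriction of $\Upsilon$ to $I$ lies in a ball of bounded radius in a fixed space of dimension $2D$. This ball has an $\epsilon$-net with $e^{o(\kappa)}$ points. A union bound over the net and the windows allows us to substitute $\rho=\Upsilon$. In view of (8.3) and (10.3), this proves the weak convergence in (iii).

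The second moments of $\Xi$ and $\Upsilon$ converge by (8.3) and (10.1). The two functions are orthogonal on every window. This completes the proof.

**11. Proof of Theorem 2.** Under the coupling of Theorem 1(i), the integral over $\mathcal I$ of the squared $W_2$-distance between the posterior law of $(p_F(x)-\hat p_n(x))/v_n(x)$ and $N(0,1)$ tends to zero in probability. Hence, for $x$ outside a set of measure $o_P(1)$, the endpoints of $C_n(x)$ are

$$
\hat p_n(x)\pm(z+o_P(1))\,v_n(x).
$$

By Theorem 1(iii), the distribution over $x$ of $(\hat p_n-p_0)/v_n$ tends to the continuous law of $Z+\sqrt2\,\tau\cos\Theta$. This gives (3.1).

For (ii), note that $\|v_n\|_2^2=V_n$. The covariance function of $\mathbb S$ is square integrable, so that $\|v_n\mathbb S(K\,\cdot)\|_2^2/V_n\to1$ in probability. By Theorem 1(i), $R_n^2/V_n\to1$.

Apply Theorem 1(iii) on subintervals on which $p_0$ is nearly constant. This gives

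$$
\|\hat p_n-p_0\|_2^2/V_n\to\mathrm E(Z+\sqrt2\,\tau\cos\Theta)^2=1+\tau^2 .
$$

Finally, the covariance operator of $\mathbb S(K\,\cdot)$ has norm at most $\pi/K$. Given the data, the inner product of $\hat p_n-p_0$ and $v_n\mathbb S(K\,\cdot)$ is therefore $o_P(V_n)$. Hence $\|p_F-p_0\|_2^2/V_n$ concentrates at $2+\tau^2$ under the posterior. The assertion on the balls follows from the first two limits in (ii).
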